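\documentclass[11pt,a4paper]{article}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{theorem}[lemma]{Theorem}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\bk}{\mathbf k}
\newcommand{\cU}{\mathcal U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Co}{\mathcal C_\omega}
\newcommand{\sT}{\mathsf T}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title{The optimal Nekhoroshev exponent for time quasiperiodic perturbations of convex systems}
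\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a convex analytic integrable Hamiltonian with $n$ degrees of freedom, and a perturbation of size $\e$ which is quasiperiodic in time with $m$ frequencies. The actions are stable for times $\exp(\e^{-a})$. For typical frequencies the conjecture of Chirikov and Lochak predicts that the best exponent is $a=1/(2(n+m))$, whereas the known theorems give about $1/(2nm)$. We prove that, for almost every frequency vector, the best exponent equals $1/(m+n\sqrt m)$ up to absolute constant factors. It is asymptotic to $1/(2n\sqrt m)$ when $1\ll m\ll n^2$, and to $1/(2m)$ when $m\gg n^2$. For a residual set of frequency vectors it is instead asymptotic to $1/(2nm)$ when $1\ll m\ll n$. Stability follows from a geometry of resonances which allows the forcing frequencies to be nearly resonant among themselves. The matching examples rest on a multiscale mechanism of Arnold diffusion.
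\end{abstract}

\section{Introduction}

In this paper we study how long the actions of a convex integrable system remain stable under a small quasiperiodic forcing. We find the order of magnitude of the best exponent in Nekhoroshev's estimate and, in two regimes, its asymptotic value.

The systems in question have a real-analytic Hamiltonian
\begin{equation}\label{ham}
H(p,q,t)=h_0(p)+\e V(p,q,\nu t),\qquad (p,q)\in\cU\times\T^n,\quad \nu\in\R^m,
\end{equation}
where $\T=\R/2\pi\Z$, $\cU\subset\R^n$ and $h_0$ is convex. One looks for the largest $a$ such that $p$ is almost constant, along all solutions, for $|t|\le\exp(\e^{-a})$.

Without forcing the answer is known. After Nekhoroshev's work \cite{Nek}, the exponent $1/(2n)$ predicted by Chirikov \cite{Chi} was obtained by Lochak and Neishtadt \cite{LN} and by P\"oschel \cite{Poe}. If one accepts a weaker confinement, it can be raised to any number below $1/(2(n-2))$ \cite{BM,ZZ}, and examples of Arnold diffusion show that this is the threshold \cite{Bes,Zha}.

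For a forcing frequency which is Diophantine with exponent $\tau\ge m-1$, Chirikov's prediction was turned in \cite{LMS} into the conjecture that one can take $a=1/(2(n+1+\tau))$. Bounemoura \cite{Bou} proved stability with $a=1/(2(n+1)(\tau+1))$. Bambusi, Barbieri, Giralt and Langella \cite{BBGL} extended his theorem to P-steep Hamiltonians, with the same exponent in the convex case. Both papers leave open which of the two values, if either, is the right one.

We show that neither is. For almost every $\nu$, the number $1/(2a)$ has to be of order
\[
m+n\sqrt m ,
\]
to be compared with $n+m$ in the conjecture and with $(n+1)m$ in \cite{Bou,BBGL}. The precise statement is Theorem \ref{main}. Its proof requires both a new stability theorem and new examples of instability.

\medskip

Let us explain how the square root arises, starting with stability. The small divisors are $k\cdot\omega+l\cdot\nu$, where $\omega=\nabla h_0(p)$ and $(k,l)\in\Z^{n+m}$ has norm at most a cutoff $K$. The stability time is exponential in $K$, so one wants to take $\sqrt\e\approx K^{-\kappa}$ with $\kappa$ as small as possible. In \cite{Bou,BBGL} the cutoff is so small that resonances acting together never generate a nonzero vector $(0,l)$. We drop this requirement and keep track of the lattice $\Gamma\subset\Z^m$ of such vectors $l$. While $\Gamma$ stays the same, the usual geometry of resonances works in a modified metric, and the actions spread by a factor of roughly $K^n$. The rank of $\Gamma$ may grow, but for typical $\nu$ it cannot reach $v$ until the actions have spread to about $K^{-m-mn/v}$. Hence it suffices to take $\kappa\approx nv+m+mn/v$, and the best choice is $v\approx\sqrt m$.

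The examples show that these repeated losses really occur. Resonances with nearly dependent normals overlap along a thin needle, whose aspect ratio can be close to $K^n$. If a very slow frequency $\lambda$ is available, the needle has translates by many vectors $\lambda z$ with $z$ integer. One can pass between neighbouring translates by releasing one resonance at a time. The translates then behave together as a new needle, longer by another factor close to $K^n$, and the procedure can be iterated. With $L$ levels one gets $\kappa\approx Ln$. Each level needs its own slow frequency, which we produce from $\nu$ by locking at most about $\kappa/m$ rotators in resonance, as in a gear train. Since there are only $n$ rotators, we can afford $L\kappa/m\approx n$, that is, $L\approx\sqrt m$.

Several tools are taken from earlier work. The normal form, and the use of covolumes to measure resonant zones, are P\"oschel's \cite{Poe}; they were adapted to quasiperiodic forcing in \cite{Bou,BBGL}. Following the span of the resonances met along a chain is in the spirit of Bourgain's separation lemmas \cite[Ch.~19]{Bourgain}. Our examples have the form introduced by Arnold \cite{Arn}. To turn a path of resonances into an orbit we use the variational methods of Bessi \cite{Bes} and Mather \cite{Mat}; see also \cite{BCV,BBB}. Transport along a layer of overlapping resonances is known in physics as modulational diffusion \cite{CLSV}.

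\medskip

Sect.~\ref{set} contains the statements and a discussion of the exponents. The main work is done in Sect.~\ref{geo}, where we first bound the size of chains of resonances and then construct long ones. In Sect.~\ref{ana} we recall the normal form lemma and estimate an action functional. In Sect.~\ref{dyn} we apply these results to the solutions of \eqref{ham}.

\section{Setting and main result}\label{set}

Throughout the paper $n,m\ge2$, the norm $\|\cdot\|$ is Euclidean, and $\cU\subset\R^n$ is an open ball. For a set $D$ of real vectors, $D_\sigma$ is its complex $\sigma$-neighbourhood and $D_\sigma^\R$ is the set of real points of $D_\sigma$. We write $\T^{n+m}_\sigma$ for the set of complex angles whose imaginary parts are all smaller than $\sigma$ in modulus.

\medskip\noindent{\bf Hypothesis 1:} $h_0$ is real-analytic and bounded on $\cU_\sigma$, and $\partial_p^2h_0\ge c_0\,\mathrm{Id}$ on $\cU^\R_\sigma$ for some $c_0>0$.

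\medskip\noindent{\bf Hypothesis 2:} $V$ is real-analytic on $\cU_\sigma\times\T^{n+m}_\sigma$, and $|V|\le1$ there.

\begin{definition}\label{def.exp}
A number $a>0$ is a stability exponent for $(n,\nu)$ if, for all $\cU,\sigma,h_0$ satisfying Hypothesis 1, there are $b,\e_*>0$ with the following property. For every $V$ satisfying Hypothesis 2 and every $0<\e<\e_*$, all solutions of \eqref{ham} with $p(0)\in\cU$ satisfy
\begin{equation}\label{nek}
\|p(t)-p(0)\|\le\e^b\qquad\text{for }|t|\le\exp(\e^{-a}).
\end{equation}
We write the supremum of the stability exponents as $1/(2N_*)$, with $N_*=N_*(n,\nu)$.
\end{definition}

The vector $\nu$ is \emph{Diophantine with exponent} $\tau\ge m-1$ if $|l\cdot\nu|\ge c\|l\|^{-\tau}$ for some $c>0$ and all $l\in\Z^m\setminus\{0\}$. It is \emph{of Roth type} if this holds for every $\tau>m-1$. Almost all vectors are of Roth type, and so are the badly approximable ones, for which $\tau=m-1$.

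\begin{theorem}\label{main}
For every $\nu\in\R^m$ of Roth type,
\begin{equation}\label{order}
\tfrac1{21}\,(m+n\sqrt m)\le N_*(n,\nu)\le 3\,(m+n\sqrt m).
\end{equation}
Moreover, for almost every $\nu\in\R^m$,
\begin{align}
N_*(n,\nu)&=n\sqrt m\,\big(1+O(\sqrt\eta)\big),\quad \eta:=\frac{\sqrt m}{n}+\frac1{\sqrt m}, &&\text{if } m\le n^2,\label{asy1}\\
N_*(n,\nu)&=m\,\big(1+O((n^2/m)^{1/3})\big), &&\text{if } m\ge n^2,\label{asy2}
\end{align}
where the implied constants are absolute.
\end{theorem}

This is a consequence of the next two theorems.

\begin{theorem}[Stability]\label{stab}
Let $\bar v\ge1$ be an integer. One has $N_*(n,\nu)\le N$ in each of the following cases.
\begin{itemize}
\item[(i)] $\nu$ is arbitrary and $N=(m+1)(n+m/2)$.
\item[(ii)] $\nu$ is Diophantine with exponent $\tau$ and
\[
N=n\bar v+\frac{\bar v(\bar v-1)}2+(\tau+1)\Big(1+\frac n{\bar v}\Big).
\]
\item[(iii)] $\nu$ belongs to a certain set of full measure, $\bar v\le m$, and
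\[
N=n+\sqrt m\,(n+\bar v)\Big(1+\frac{3\bar v}m\Big)+m\Big(1+\frac n{\bar v}\Big).
\]
\end{itemize}
\end{theorem}

\begin{theorem}[Instability]\label{instab}
Let $h_0(p)=\frac12\,p\cdot p$ and $\sigma=1$.
\begin{itemize}
\item[(i)] Let $\nu$ be of Roth type and
\begin{equation}\label{kappa.low}
0<\kappa<\max\Big\{m,\ \frac{m-1}{\sqrt{m-1}+4}\big(n-\sqrt m-5-(6mn)^{1/3}\big)\Big\}.
\end{equation}
There is $C>0$ such that, for every small $\e>0$, there are a trigonometric polynomial $V$ on $\T^{n+m}$ satisfying Hypothesis 2, a solution of \eqref{ham} and a time $t_*$ with
\begin{equation}\label{drift}
\|p(0)\|\le C,\qquad \|p(t_*)-p(0)\|\ge\tfrac12,\qquad 0<t_*\le\exp\big(C\e^{-1/(2\kappa)}\big).
\end{equation}
\item[(ii)] Let $n\ge2m$. For $\nu$ in a residual subset of $\R^m$, the same holds along a sequence $\e\to0$ with $\kappa=(m-1)(n-2m+2)$.
\end{itemize}
In both cases $N_*(n,\nu)\ge\kappa$.
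\end{theorem}

Some comments are in order.

The conjecture of \cite{Chi,LMS}, stated as Conjecture 1 in \cite{Bou}, implies $N_*\le n+1+\tau$. By \eqref{order}, this fails for badly approximable $\nu$ by a factor which is unbounded as $n,m\to\infty$. By \eqref{asy2}, the conjectured value is asymptotically correct when $m\gg n^2$.

The estimate of \cite{Bou,BBGL} reads $N_*\le(n+1)(\tau+1)$. Theorem \ref{stab}(ii) improves it whenever $\tau>4$, already with $\bar v=2$. The choice $\bar v=\lceil\sqrt{\tau+1}\,\rceil$ gives
\begin{equation}\label{dioph.bound}
N_*(n,\nu)\le 3\big(\tau+1+n\sqrt{\tau+1}\big).
\end{equation}
Among bounds depending only on $n$ and $\tau$, this one is optimal up to an absolute constant. Indeed, one can apply \eqref{order} to a badly approximable vector with $m=\lfloor\tau\rfloor+1$.

The product $nm$ does appear for other frequencies. By Theorems \ref{stab}(i) and \ref{instab}(ii), $N_*=nm\,(1+O(1/m+m/n))$ for $n\ge 2m$ and $\nu$ in a residual set. Thus measure and category give different answers.

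We also point out what is not proved. We do not find the exact value of $N_*$ for given $n$ and $m$, we do not optimize $b$, and we do not treat non-convex $h_0$. As in the autonomous examples \cite{Bes,Zha}, the function $V$ in Theorem \ref{instab} depends on $\e$, within a bounded set of analytic functions.

\section{Geometric construction}\label{geo}

\subsection{Preliminaries}

From now on $K$ is a large integer and $r=K^{-\kappa}$, with $\kappa>0$ fixed. The constants implied by $\lesssim$, $\simeq$ and $O(\cdot)$ may depend on $n,m,\nu,\kappa,h_0,\sigma$, but not on $K$, $\e$ or $V$. The symbol $o(\cdot)$ refers to $K\to\infty$. For $\bk=(k,l)\in\Z^n\times\Z^m$ we write
\[
\bk(\omega):=k\cdot\omega+l\cdot\nu .
\]
We put $\omega(p)=\nabla h_0(p)$ and let $\Co\ge1$ be a bound for $\|\partial^2_ph_0\|$ on $\cU_{\sigma/2}$.

Given a lattice $\Lambda$, we denote by $\Lambda_\R$ its real span, by $\Pi_\Lambda$ the orthogonal projector onto $\Lambda_\R$, and by $|\Lambda|$ its covolume, with $|\{0\}|=1$. A lattice of integer vectors is \emph{maximal} if it contains all integer points of its span.

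Let $\Lambda\subset\Z^{n+m}$ be maximal of rank $s$. Let $\tilde\Lambda$ be its projection to $\Z^n$, and set
\[
\Gamma(\Lambda):=\{l\in\Z^m:(0,l)\in\Lambda\},\qquad M(\Lambda):=\frac{K^s}{|\tilde\Lambda|\,|\Gamma(\Lambda)|}.
\]
The lattice $\Gamma=\Gamma(\Lambda)$ is maximal in $\Z^m$. The admissible modules of \cite{Bou,BBGL} are those with $\Gamma=\{0\}$.

The map $\sT(k,l):=(k,\Pi_\Gamma l)$ does not increase norms and sends $\Lambda_\R$ bijectively onto $\tilde\Lambda_\R\times\Gamma_\R$. Completing a basis of $\{0\}\times\Gamma$ to a basis of $\Lambda$, one sees that $|\sT\Lambda|=|\tilde\Lambda||\Gamma|$. Define $Y_\Lambda(\omega)\in\tilde\Lambda_\R\times\Gamma_\R$ by
\[
Y_\Lambda(\omega)\cdot\sT\bk=\bk(\omega)\qquad\forall\,\bk\in\Lambda .
\]
The second component of this vector is $\Pi_\Gamma\nu$, and the first one is $\Pi_{\tilde\Lambda}\omega$ plus a constant. Therefore
\begin{equation}\label{Y}
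\|\Pi_\Gamma\nu\|\le\|Y_\Lambda(\omega)\|,\qquad \|Y_\Lambda(\omega)-Y_\Lambda(\omega')\|=\|\Pi_{\tilde\Lambda}(\omega-\omega')\|.
\end{equation}

\begin{lemma}\label{wedge}
Let $\Lambda'\subset\Lambda$ be maximal lattices such that $\Lambda'=\{0\}$ or $\Gamma(\Lambda')=\Gamma(\Lambda)$. Assume that $\Lambda_\R$ is spanned by $\Lambda'$ and by some integer vectors $\bk$ with $\|\bk\|\le K$. Then $M(\Lambda)\ge M(\Lambda')$. If moreover $|\bk(\omega)|\le K\delta$ for these vectors and $\|Y_{\Lambda'}(\omega)\|\le\delta$, then
\[
\|Y_\Lambda(\omega)\|\le(n+m+1)\,\delta\,\frac{M(\Lambda)}{M(\Lambda')}.
\]
\end{lemma}

\begin{proof}
Among the given vectors choose $\bk_1,\dots,\bk_j$ forming a basis of $\Lambda_\R/\Lambda'_\R$. Let $\sT$ be the map associated with $\Gamma(\Lambda)$. Let $w'$ be the exterior product of a basis of $\sT\Lambda'$, with $w'=1$ if $\Lambda'=\{0\}$, and let $w=w'\wedge\sT\bk_1\wedge\dots\wedge\sT\bk_j$. Then
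\[
|\sT\Lambda|\le\|w\|\le K^j\|w'\|,\qquad \frac{M(\Lambda)}{M(\Lambda')}=\frac{K^j\|w'\|}{|\sT\Lambda|},
\]
which gives the first claim. The vector $Y=Y_\Lambda(\omega)$ lies in $\sT\Lambda_\R$, and its orthogonal projection onto $\sT\Lambda'_\R$ is $Y_{\Lambda'}(\omega)$. Hence its interior products satisfy $\|\iota_Yw\|=\|Y\|\|w\|$ and $\|\iota_Yw'\|\le\delta\|w'\|$. The Leibniz rule gives $\|\iota_Yw\|\le(j+1)\delta K^j\|w'\|$, and the second claim follows.
\end{proof}

\subsection{Chains and their diameters}

For $p\in\cU^\R_{\sigma/2}$ let
\[
S(p):=\{\bk\in\Z^{n+m}:\ \|\bk\|\le K,\ |\bk(\omega(p))|\le3\Co Kr\}.
\]
Given a finite sequence $(p_j)$ in $\cU^\R_{\sigma/2}$ and an interval $I$ of indices, let $\Lambda_I$ be the smallest maximal lattice containing all the sets $S(p_j)$, $j\in I$.

\begin{definition}
The sequence $(p_j)$ is a \textbf{chain} if $\|p_{j+1}-p_j\|\le r$ for all $j$ and, for every interval $I$,
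\[
\dist\big(p_i-p_j,(\tilde\Lambda_I)_\R\big)\le r\qquad\forall\, i,j\in I.
\]
\end{definition}

We will see that sampling a solution over an exponentially long time produces a chain. The size of a chain is controlled by the following object, which involves only $\nu$. The constant $C_0\ge1$ is fixed in Proposition \ref{diam}.

\begin{definition}
A \textbf{flag} is a sequence $\{0\}=\Gamma_0\subsetneq\Gamma_1\subsetneq\dots\subsetneq\Gamma_u$, $u\ge0$, of maximal lattices in $\Z^m$. Let $v_i$ be the rank of $\Gamma_i$, and set
\[
\rho_0:=C_0K^nr,\qquad \rho_i:=C_0\,\frac{K^{n+v_i}}{|\Gamma_i|}\,\rho_{i-1}.
\]
The \textbf{radius} of the flag is $\rho_u$. The flag is \textbf{resonant} if
\begin{equation}\label{resflag}
|\Gamma_i|\le K^{n+v_i}\quad\text{and}\quad\|\Pi_{\Gamma_i}\nu\|\le\rho_i\qquad\forall\, i=0,\dots,u.
\end{equation}
\end{definition}

\begin{proposition}[Diameters]\label{diam}
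There is $C_0$, depending only on $n,m,c_0,\Co$, such that the diameter of any chain is at most the radius of some resonant flag.
\end{proposition}

\begin{proof}
Write $\omega_j=\omega(p_j)$, $\Gamma_I=\Gamma(\Lambda_I)$ and $\diam I=\max_{i,j\in I}\|p_i-p_j\|$. If $\Gamma_I$ has rank $v$, then $\Lambda_I$ has rank at most $n+v$. Using Lemma \ref{wedge} and $|\tilde\Lambda_I|\ge1$, we get
\begin{equation}\label{Mbounds}
1\le M(\Lambda_I)\le K^{n+v}/|\Gamma_I|.
\end{equation}

{\sc Step 1.} Fix an interval $I_0$ and put $\Gamma=\Gamma_{I_0}$. Let $\rho\ge r$ bound the diameters of all intervals $I\subset I_0$ with $\Gamma_I\ne\Gamma$. We claim that, if $I\subset I_0$, $\Gamma_I=\Gamma$ and $\Lambda=\Lambda_I$ has rank $s$, then
\begin{equation}\label{step1}
\diam I+\max_{j\in I}\|Y_\Lambda(\omega_j)\|\le C^{(s)}\rho\,M(\Lambda),
\end{equation}
where the constants $1\le C^{(0)}\le C^{(1)}\le\dots$ depend only on $n,m,c_0,\Co$.

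We argue by induction on $s$. Fix $j\in I$. If $\Lambda_{\{j\}}=\Lambda$, as always happens for $s=0$, we apply Lemma \ref{wedge} at $\omega_j$ with $\Lambda'=\{0\}$ and $\delta=3\Co r$. Otherwise we enlarge $\{j\}$ one index at a time. We find intervals $j\in I'\subset I''\subset I$ such that $I''\setminus I'$ is a single index and $\Lambda_{I'}\ne\Lambda_{I''}=\Lambda$. The vectors $\bk\in S(p_i)$, $i\in I''$, span $\Lambda_\R$ and satisfy
\[
|\bk(\omega_j)|\le\Co K(\diam I'+4r).
\]
There are two cases.
\begin{itemize}
\item If $\Gamma_{I'}\ne\Gamma$, then $\diam I'\le\rho$. We apply Lemma \ref{wedge} with $\Lambda'=\{0\}$ and $\delta=5\Co\rho$.
\item If $\Gamma_{I'}=\Gamma$, then \eqref{step1} holds for $I'$ by induction. We apply Lemma \ref{wedge} with $\Lambda'=\Lambda_{I'}$ and $\delta=\Co(C^{(s-1)}+4)\rho M(\Lambda')$.
\end{itemize}
In all cases $\|Y_\Lambda(\omega_j)\|\lesssim\rho M(\Lambda)$. Next, for $i,j\in I$, convexity and the definition of a chain give
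\[
c_0\|p_i-p_j\|^2\le(p_i-p_j)\cdot(\omega_i-\omega_j)\le\|p_i-p_j\|\Big(\|\Pi_{\tilde\Lambda}(\omega_i-\omega_j)\|+\Co r\Big).
\]
By \eqref{Y} we obtain $\diam I\lesssim\rho M(\Lambda)$, which proves \eqref{step1}.

{\sc Step 2.} Take $C_0=C^{(n+m)}$. By induction on the rank of $\Gamma_{I_0}$, we attach to every interval $I_0$ a resonant flag which ends with $\Gamma_{I_0}$ and has radius at least $\diam I_0$.

If $\Gamma_{I_0}=\{0\}$, the trivial flag works, by Step 1 with $\rho=r$ and \eqref{Mbounds}. Otherwise consider the trivial flag and the flags attached to the intervals $I\subset I_0$ with $\Gamma_I\subsetneq\Gamma_{I_0}$. Choose among them one of largest radius $\rho$, and append $\Gamma_{I_0}$ to it. By \eqref{step1}, \eqref{Mbounds} and \eqref{Y}, the new flag is resonant and its radius is at least $\diam I_0$.
\end{proof}

\subsection{The radius of a resonant flag}

The set of full measure in Theorem \ref{stab}(iii) consists of the vectors of Roth type which satisfy the next lemma.

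\begin{lemma}\label{metric}
For almost every $\nu\in\R^m$ there is $c>0$ such that every flag with $u\ge1$ and $v_u<m$ satisfies
\[
\prod_{j=1}^u\|\Pi_{\Gamma_j}\nu\|^{v_j-v_{j-1}}\,|\Gamma_j|^{v_{j+1}-v_{j-1}+1}\ge c,\qquad\text{where } v_{u+1}:=m.
\]
\end{lemma}

\begin{proof}
Fix the ranks. By \cite[Theorem 5]{Kim}, the number of flags of these ranks with $|\Gamma_j|\le H_j$ for all $j$, averaged over all unimodular lattices of $\R^m$ in place of $\Z^m$, is a constant times $\prod_jH_j^{v_{j+1}-v_{j-1}}$. Restrict the average to lattices $g\Z^m$ with $g$ close to the identity, as in \cite[Appendix B]{LMP}. Since such $g$ change covolumes by a factor at most $2$, the number for $\Z^m$ itself is $\lesssim\prod_jH_j^{v_{j+1}-v_{j-1}}$. Fix $\theta\in(\frac m{m+1},1)$. A dyadic decomposition gives
\[
\sum_{\text{flags}}\ \prod_j|\Gamma_j|^{-\theta(v_{j+1}-v_{j-1}+1)}<\infty .
\]
Now $\|\Pi_{\Gamma_j}\nu\|\ge\|(\Pi_{\Gamma_j}-\Pi_{\Gamma_{j-1}})\nu\|$, and the projectors on the right have mutually orthogonal ranges of dimensions $v_j-v_{j-1}$. As $\theta<1$, the integral of $\prod_j\|\Pi_{\Gamma_j}\nu\|^{-\theta(v_j-v_{j-1})}$ over a ball is bounded uniformly in the flag. Raise the product in the statement to the power $-\theta$ and sum over all flags. The result is locally integrable in $\nu$, hence finite almost everywhere.
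\end{proof}

\begin{proposition}\label{radius}
Let $\nu$ and $N$ be as in one of the cases of Theorem \ref{stab}, and let $\kappa>N$. For $K$ large, every resonant flag has radius $\lesssim K^{-(\kappa-N)}$.
\end{proposition}

\begin{proof}
Write $|\Gamma_i|=K^{\gamma_i}$, so that $0\le\gamma_i\le n+v_i$. Then $\rho_i\simeq K^{-x_i}$, where
\[
x_0=\kappa-n,\qquad x_i=x_{i-1}-(n+v_i-\gamma_i).
\]
We must show that $x_u\ge\kappa-N$. In case (i) this is immediate, since the ranks are distinct and $\sum_{v=0}^m(n+v)=N$.

Suppose that $\nu$ is Diophantine with exponent $\tau$, and let $i\ge1$. By Minkowski's theorem $\Gamma_i$ contains some $l\ne0$ with $\|l\|\lesssim K^{\gamma_i/v_i}$. Since $\rho_i\ge|l\cdot\nu|/\|l\|\gtrsim\|l\|^{-\tau-1}$, we have $x_i\le(\tau+1)\gamma_i/v_i+o(1)$. As $v_i\le m\le\tau+1$, it follows that
\[
x_{i-1}\le n+v_i+\Big(\frac{\tau+1}{v_i}-1\Big)\gamma_i+o(1)\le(\tau+1)\Big(1+\frac n{v_i}\Big)+o(1).
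\]
With $B:=(\tau+1)(1+n/\bar v)$, we have shown that
\begin{equation}\label{barrier}
v_i\ge\bar v\quad\Longrightarrow\quad x_{i-1}\le B+o(1).
\end{equation}

In case (ii), as long as $v_i<\bar v$ we have $x_i\ge\kappa-\sum_{v=0}^{\bar v-1}(n+v)=B+\kappa-N$. A first index with $v_i\ge\bar v$ would contradict \eqref{barrier}. So there is none, and $x_u\ge B+\kappa-N$.

In case (iii), set
\[
y_i:=(n+\bar v)\Big(1+\frac{3\bar v}m\Big)-\frac1m\sum_{j=1}^ix_j,\qquad \psi_i:=x_i-\sqrt m\,y_i .
\]
Then $\psi_0=m(1+n/\bar v)+\kappa-N>n+\bar v$. Choose $\tau>m-1$ such that $B<\psi_0$. We claim that $x_i\ge\psi_i\ge\psi_0$ as long as $v_i<\bar v$. By \eqref{barrier}, this concludes the proof as in case (ii).

The claim is clear for $i=0$. Assume it for the indices less than $i$, and let $v_i<\bar v$. Then $x_i\ge\psi_0-(n+\bar v)>0$. Apply Lemma \ref{metric} to the flag $\Gamma_0,\dots,\Gamma_i$. Since $1+\sum_{1\le j<i}(v_{j+1}-v_{j-1}+1)\le3v_i$, for $K$ large we get
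\[
\sum_{j=1}^ix_j\le\sum_{j=1}^i(v_j-v_{j-1})x_j\le m\gamma_i+3v_i(n+\bar v)+o(1)\le m\gamma_i+3\bar v(n+\bar v).
\]
Therefore $0\le x_{i-1}-x_i\le n+\bar v-\gamma_i\le y_i$. In particular $y_i\ge0$, so $x_i\ge\psi_i$. Moreover
\[
\psi_i-\psi_{i-1}=x_i-x_{i-1}+\frac{x_i}{\sqrt m}\ge-y_i+\frac{x_i}{\sqrt m}=\frac{\psi_i}{\sqrt m}.
\]
Thus $(1-m^{-1/2})\psi_i\ge\psi_{i-1}>0$, whence $\psi_i\ge\psi_{i-1}$.
\end{proof}

\subsection{Resonant paths}\label{paths}

We turn to the geometry behind the examples. One degree of freedom will be a pendulum, so we work in the frequency space $\R^d$ of the remaining $d:=n-1$ rotators. Accordingly, now $\bk=(k,l)\in\Z^d\times\Z^m$. All objects depend on $K$, and the implied constants do not.

\begin{definition}\label{def.path}
A segment in $\R^d$ of length $\lesssim1$ is \textbf{resonant} if there is a set $S\subset\Z^{d+m}$ of at most $n$ vectors such that:
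\begin{itemize}
\item[(P1)] $\|\bk\|\lesssim K$ and $|\bk(\omega)|\lesssim Kr$ for all $\bk\in S$ and all $\omega$ in the segment;
\item[(P2)] the direction of the segment lies in the span of the vectors $k$, $(k,l)\in S$;
\item[(P3)] some integer combination of the elements of $S$, with coefficients bounded by $K^{O(1)}$, equals $(0,l)$ with $r\le l\cdot\nu\le Kr$.
\end{itemize}
Two points are \textbf{linked} if they are joined by a polygonal line made of at most $K^{O(1)}$ resonant segments. The number $\kappa$ is \textbf{attained} along an infinite set $\cK$ of integers if, for all large $K\in\cK$ and $r=K^{-\kappa}$, there are two linked points of norm $\lesssim1$ at distance at least $1/2$.
\end{definition}

\begin{proposition}[Multiscale paths]\label{cascade}
Let $L\ge0$, $n_0\ge2$ and $n_1,\dots,n_{L+1}\ge1$ be integers, and define
\begin{equation}\label{recursion}
d_i:=n_0+\dots+n_i,\qquad\kappa_1:=d_0,\qquad\kappa_{i+1}:=\kappa_i+d_i-1 .
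\end{equation}
Assume that $d_{L+1}+L\le d$, and that for each $K\in\cK$ there are $l_1,\dots,l_{L+1}\in\Z^m$ with
\begin{equation}\label{slow}
\|l_i\|\le K^{n_i},\qquad K^{-\kappa_i}\le\lambda_i:=l_i\cdot\nu\le2K^{-\kappa_i}.
\end{equation}
Then $\kappa=\kappa_{L+1}$ is attained along $\cK$.
\end{proposition}

The proof occupies the rest of this subsection. The needles of level $i=0,\dots,L$ will have length of order $R_i:=\lambda_{i+1}K^{d_i}$. By \eqref{recursion} and \eqref{slow},
\begin{equation}\label{scales}
1\le R_0\le2,\qquad\text{and}\qquad \lambda_i=o(R_i),\quad R_i=o(R_{i-1})\quad\text{for } 1\le i\le L .
\end{equation}

\paragraph{Gear trains.} Choose distinct vectors of the standard basis of $\R^d$ and call them $g_{i,j}$ ($0\le i\le L+1$, $1\le j\le n_i$) and $u_1,\dots,u_L$. For $0\le i\le L$, let $E_i$ be the span of the $g_{i',j}$ and $u_{i'}$ with $i'\le i$. Put $l_0=0$ and $l_{i,j}=\lfloor K^{j-n_i}l_i\rfloor$ for $1\le j\le n_i$, taking integer parts componentwise. With the conventions $g_{i,0}=0$ and $l_{i,0}=0$, define
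\begin{gather*}
\cG_i:=\big\{(g_{i,j}-Kg_{i,j-1},\ Kl_{i,j-1}-l_{i,j}):\ 1\le j\le n_i\big\},\\
g_i:=g_{i,n_i},\qquad G_i:=\sum_jK^jg_{i,j},\qquad\omega^*:=\sum_{i,j}(l_{i,j}\cdot\nu)\,g_{i,j}.
\end{gather*}
Since $l_{i,j}\cdot\nu=K^{j-n_i}\,l_i\cdot\nu+O(1)$, we have $\|\omega^*\|\lesssim1$. Each $(k,l)\in\cG_i$ has norm $\lesssim K$ and satisfies $k\cdot G_i\in\{0,K\}$. The equations $\bk(\omega)=0$, $\bk\in\cG_i$, hold exactly when $\omega$ and $\omega^*$ have the same components along $g_{i,1},\dots,g_{i,n_i}$. For $i\ge1$ they imply $g_i\cdot\omega=\lambda_i$: the last rotator of the train turns at the slow frequency $\lambda_i$. Finally,
\begin{equation}\label{horner}
\sum_{j}K^{n_i-j}\,(g_{i,j}-Kg_{i,j-1},\ Kl_{i,j-1}-l_{i,j})=(g_i,-l_i).
\end{equation}

\paragraph{Needles.} For $U\in E_i\cap\Z^d$ we define a set $X_i(U)\subset E_L$ by descending induction on $i$. We start from
\[
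X_L(U):=\{t\lambda_{L+1}U:\ 1\le t\le2\}.
\]
For $1\le i\le L$ and $U\in E_{i-1}\cap\Z^d$, let $\cZ(U)$ be the set of $z\in E_{i-1}\cap\Z^d$ such that $\|z-tU\|_\infty\le1$ for some $t\in[1,2]$. We put
\begin{equation}\label{needle}
X_{i-1}(U):=\bigcup_{z\in\cZ(U)}\big(\lambda_iz+X_i(U_z)\big),\qquad U_z:=K^{n_i}z+G_i .
\end{equation}
By \eqref{scales}, if $\|U\|\lesssim K^{d_i}$ then all points of $X_i(U)$ have norm $\lesssim R_i$.

Choosing $z=U$ at each step, and $t=1$ at the last one, we obtain a distinguished point $\xi_i(U)\in X_i(U)$. It is a fixed scalar multiple of $U$ plus a vector independent of $U$. Hence
\begin{equation}\label{special}
\xi_i(U)-\xi_i(U')\in\R\,(U-U').
\end{equation}

The sets $X_i(U)$ need not be connected, but their projections contain long intervals.

\begin{lemma}\label{interval}
Let $U\in E_i\cap\Z^d$ and $\ell\in E_i$ satisfy $\|\ell\|\lesssim1$ and $|\ell\cdot U|\simeq K^{d_i}$. For $K$ large, the set $\ell\cdot X_i(U)$ contains $s\lambda_{i+1}\,\ell\cdot U$ for every $s\in[\frac54,\frac74]$.
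\end{lemma}

\begin{proof}
This is clear for $i=L$. Assume it at level $i$, and let $U,\ell$ be as in the statement at level $i-1$. For $z\in\cZ(U)$, the number $\ell\cdot U_z=K^{n_i}\ell\cdot z$ has modulus $\simeq K^{d_i}$. So $\ell\cdot(\lambda_iz+X_i(U_z))$ contains an interval of length $\simeq R_i$ centred at $\lambda'\,\ell\cdot z$, where
\[
\lambda':=\lambda_i+\tfrac32\lambda_{i+1}K^{n_i}=\lambda_i\Big(1+\frac{3R_i}{2R_{i-1}}\Big)=\lambda_i(1+o(1)).
\]
Given $s$, take $t=s\lambda_i/\lambda'\in[1,2]$ and $z=\lfloor tU\rfloor$. The centre then differs from $s\lambda_i\,\ell\cdot U$ by $O(\lambda_i)=o(R_i)$.
\end{proof}

\paragraph{Linkages.} A \emph{linkage of level} $i$ is a pair $(S,U)$ of the following kind. The set $S$ consists of integer vectors $(k,l)$ whose components $k$ are linearly independent and span a subspace $W\subset E_i$. The vector $U$ lies in $E_i\cap\Z^d$, and
\begin{equation}\label{linkage}
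\|(k,l)\|\lesssim K,\quad|k\cdot U|\lesssim K\quad\forall\,(k,l)\in S,\qquad\|U\|\simeq\|\Pi_WU\|\simeq K^{d_i}.
\end{equation}
We associate with it
\[
F:=E_i\cap W^\perp,\qquad P_S:=\{\omega\in\omega^*+E_i:\ \bk(\omega)=0\ \ \forall\,\bk\in S\}.
\]
Thus $P_S$ is an affine space with direction $F$.

The next lemma is the key step. The constants in its conclusion depend on those in \eqref{linkage}. They deteriorate from one level to the next, which is harmless because $L$ is fixed.

\begin{lemma}\label{link}
Let $(S,U)$ be a linkage of level $i$. For $K$ large, any two points of $P_S+X_i(U)$ with the same projection onto $F$ are linked.
\end{lemma}

\begin{proof}
Let first $i=L$. The difference of the two points lies in $W$ and has norm at most $\lambda_{L+1}\|U\|\lesssim1$. The segment joining them is contained in the convex set $P_S+X_L(U)$, on which $|\bk(\omega)|\le2\lambda_{L+1}|k\cdot U|\lesssim Kr$ for $\bk\in S$. On the same set the elements of $\cG_{L+1}$ vanish, and $(g_{L+1},0)$ takes the value $\lambda_{L+1}\in[r,2r]$. So the segment is resonant, with the set $S\cup\cG_{L+1}\cup\{(g_{L+1},0)\}$. Property (P3) follows from \eqref{horner}.

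Assume now the lemma at level $i\ge1$. Let $(S,U)$ be a linkage of level $i-1$, with spaces $W$ and $F$, and fix $\varphi\in F$.

{\sc Step 1: translates.} Let $z$ be an integer point of $E_{i-1}+\R u_i$ at distance $O(1)$ from $\cZ(U)$, and let $U_z$ be given by the formula in \eqref{needle}. For an integer vector $\bk=(k,l)$ with $k\in E_{i-1}+\R u_i$, put
\[
\bk^z:=\big(k-(k\cdot z)g_i,\ l\big).
\]
The first component of $\bk^z$ is orthogonal to $U_z$. Moreover $\bk^z(\omega)=\bk(\omega-\lambda_iz)$ whenever $g_i\cdot\omega=\lambda_i$. Define
\[
S_z:=\cG_i\cup\{\bk^z:\bk\in S\}\cup\{(u_i,0)^z\}.
\]
For $(k,l)\in S$ we have $|k\cdot z|\lesssim K$, and also $|u_i\cdot z|\lesssim1$. So the elements of $S_z$ have norm $\lesssim K$. Their first components form a basis of $W\oplus\R u_i\oplus\mathrm{span}_j(g_{i,j})$. Since $\Pi_WU_z=K^{n_i}\Pi_Wz$ has norm $\simeq K^{d_i}$, the pair $(S_z,U_z)$ is a linkage of level $i$. It has the same space $F$, and $P_{S_z}=P_S+\lambda_iz$. By induction, any two points of the nonempty set
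\[
\cX_z:=\{\omega\in P_S+\lambda_iz+X_i(U_z):\ \Pi_F\omega=\varphi\}
\]
are linked. In view of \eqref{needle}, it remains to link the sets $\cX_z$, $z\in\cZ(U)$, to one another.

{\sc Step 2: releasing one resonance.} Let $z\in\cZ(U)$, and let $y\in E_{i-1}\cap\Z^d$ satisfy
\begin{equation}\label{goodstep}
\|y\|\le3,\qquad|y\cdot\Pi_WU|\gtrsim K^{d_{i-1}} .
\end{equation}
Put $\zeta=y+u_i$ and $z'=z+\zeta$. We show that $\cX_z$ is linked to $\cX_{z'}$. Define
\[
S':=\cG_i\cup\big\{(k-(k\cdot y)u_i,\ l)^z:\ (k,l)\in S\big\}.
\]
The vectors $k-(k\cdot y)u_i$ are orthogonal to $\zeta$, so $S'$ does not change if $z$ is replaced by $z'$. Let $W'$ and $F'$ be the spaces associated with $S'$. Then
\[
F'=F+\R\zeta,\qquad P_{S'}=P_S+\lambda_iz+\R\zeta\ \supset\ P_{S_z}\cup P_{S_{z'}} .
\]
Let $w=\Pi_WU/\|\Pi_WU\|$. The vector $w-(w\cdot y)u_i$ belongs to $W'$ and has norm at most $4$. Its scalar products with $U_z$ and $U_{z'}$ are $\simeq K^{d_i}$. Hence both $(S',U_z)$ and $(S',U_{z'})$ are linkages of level $i$.

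Set $\ell:=\zeta-\Pi_F\zeta=\Pi_Wy+u_i$, so that $F'$ is the orthogonal sum of $F$ and $\R\ell$. By \eqref{goodstep},
\[
|\ell\cdot U_z|\simeq K^{d_i},\qquad\ell\cdot U_{z'}-\ell\cdot U_z=K^{n_i}\,\ell\cdot\zeta=o(K^{d_i}).
\]
The function $\ell\cdot\omega$ takes a constant value $\ell_0$ on $P_S$, and every translate of $P_S$ contains a point whose projection onto $F$ is $\varphi$. Thus
\[
\ell\cdot\cX_z=\ell_0+\lambda_i\,\ell\cdot z+\ell\cdot X_i(U_z),
\]
and likewise for $z'$. By Lemma \ref{interval} and \eqref{scales}, these two sets contain intervals of length $\simeq R_i$ whose centres differ by $o(R_i)$. So there are $\omega\in\cX_z$ and $\omega'\in\cX_{z'}$ with $\ell\cdot\omega=\ell\cdot\omega'$, that is, with $\Pi_{F'}\omega=\Pi_{F'}\omega'$.

By \eqref{special}, $\xi_i(U_{z'})-\xi_i(U_z)\in\R\zeta\subset F'$. Therefore
\[
P_{S'}+\xi_i(U_z)=P_{S'}+\xi_i(U_{z'}).
\]
Let $\omega''$ be the point of this affine space with $\Pi_{F'}\omega''=\Pi_{F'}\omega$. The inductive hypothesis for $(S',U_z)$ links $\omega$ to $\omega''$. The one for $(S',U_{z'})$ links $\omega''$ to $\omega'$.

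{\sc Step 3: conclusion.} Let $e'$ be a standard basis vector of $E_{i-1}$ for which $|e'\cdot\Pi_WU|$ is largest. Let $z$ and $z+e$ be points of $\cZ(U)$ with $\|e\|=1$. Both $y=2e'+e$ and $y=2e'$ satisfy \eqref{goodstep}. By Step 2, $\cX_z$ and $\cX_{z+e}$ are both linked to $\cX_{z+e+2e'+u_i}$, hence to each other.

Finally, $\cZ(U)$ is connected by unit steps. Indeed, it is the union over $t\in[1,2]$ of the boxes of integer points $\{\|z-tU\|_\infty\le1\}$, and boxes with close values of $t$ intersect. Since $\cZ(U)$ has at most $K^{O(1)}$ points, at most $K^{O(1)}$ segments are used in all.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cascade}]
The pair $(\cG_0,G_0)$ is a linkage of level $0$, with $F=\{0\}$ and $P_{\cG_0}=\{\omega^*\}$. By Lemma \ref{link}, any two points of $\omega^*+X_0(G_0)$ are linked. These points have norm $\lesssim1$. By Lemma \ref{interval} with $\ell=g_0$, two of them are at distance at least $R_0/2\ge1/2$.
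\end{proof}

\subsection{Choice of the constants}

We need a standard form of Khintchine's transference principle, whose proof we recall.

\begin{lemma}\label{dense}
Let $\nu$ be of Roth type and $0<\beta<m-1$. For $Q$ large, every interval of length $Q^{-\beta}$ contained in $[-2,2]$ contains a number $l\cdot\nu$ with $l\in\Z^m$, $\|l\|\le Q$.
\end{lemma}

\begin{proof}
Fix $\theta>0$ with $(1+\theta)\beta<m-1$. By Dirichlet's theorem and the Roth condition, there are $l^{(j)}\in\Z^m$ such that
\[
\|l^{(j)}\|\lesssim2^j,\qquad 2^{-j(m-1+\theta)}\lesssim|l^{(j)}\cdot\nu|\lesssim2^{-j(m-1)} .
\]
Divide the midpoint $x$ of the interval by $l^{(0)}\cdot\nu$, divide the remainder by $l^{(1)}\cdot\nu$, and continue up to the index $j_*$. The $j$-th integer quotient is $O(2^{j\theta})$. We obtain $l$ with $\|l\|\lesssim2^{j_*(1+\theta)}$ and $|x-l\cdot\nu|\lesssim2^{-j_*(m-1)}$. It suffices to take the largest $j_*$ for which the first bound ensures $\|l\|\le Q$.
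\end{proof}

\begin{proposition}\label{attained}
\begin{itemize}
\item[(i)] If $\nu$ is of Roth type and $\kappa$ satisfies \eqref{kappa.low}, then some $\kappa'\ge\kappa$ is attained along the set of all positive integers.
\item[(ii)] Let $n\ge2m$. For $\nu$ in a residual set, some $\kappa'\ge(m-1)(n-2m+2)$ is attained along an infinite set of integers.
\end{itemize}
\end{proposition}

\begin{proof}
(i) We first show that every $\kappa'\in(1,m)$ is attained; this is Chirikov's overlap of resonances. Let $r=K^{-\kappa'}$ and let $e$ be a standard basis vector of $\R^d$. Cut $[0,1]e$ into segments of length at most $Kr$. Apply Lemma \ref{dense} with $Q=K$ and $\kappa'-1<\beta<m-1$. It gives a vector $l$ with $Kr/2\le l\cdot\nu\le Kr$. For each segment it also gives a vector $l'$ with $|e\cdot\omega-l'\cdot\nu|\le2Kr$ on that segment. All these vectors have norm at most $K$, so each segment is resonant with $S=\{(e,-l'),(0,l)\}$.

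For the second term in \eqref{kappa.low} we may assume $n\ge6$. Put $s=\sqrt{m-1}\ge1$, and define infinite sequences by \eqref{recursion} together with
\[
n_0=2,\qquad n_i=\lfloor\kappa_i/s^2\rfloor+1 .
\]
Let $L\ge0$ be the largest integer with $d_{L+1}+L\le n-1$; it exists because $d_1\le5$. As $\kappa_i/n_i<m-1$, Lemma \ref{dense} provides \eqref{slow} for all large $K$. So $\kappa':=\kappa_{L+1}$ is attained, and it remains to bound it from below.

The numbers $\Delta_i:=sd_{i-1}-\kappa_i$ satisfy $\Delta_1=2s-2\le s^2$ and
\[
\Delta_{i+1}=(s-1)d_i-\kappa_i+1\le(s-1)\Big(d_{i-1}+\frac{\kappa_i}{s^2}+1\Big)-\kappa_i+1\le\Big(1-\frac1s\Big)\Delta_i+s .
\]
Hence $\Delta_i\le s^2$ for all $i$. We deduce in turn
\[
d_L\le\frac{\kappa'}s+s,\qquad n_{L+1}\le\frac{\kappa'}{s^2}+1,\qquad\kappa_{L+2}\le3\kappa'+s,\qquad n_{L+2}\le\frac{3\kappa'}{s^2}+2 .
\]
By the maximality of $L$,
\begin{equation}\label{nL}
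n<d_{L+2}+L+2\le\frac{s+4}{s^2}\,\kappa'+s+5+L .
\end{equation}
On the other hand $d_i\ge i+2$, so $\kappa_i\ge i^2/2$ and $n\ge\sum_{i=1}^L\kappa_i/s^2\ge L^3/(6m)$. Inserting $L\le(6mn)^{1/3}$ in \eqref{nL} gives the required bound.

(ii) Take $L=m-2$, $n_0=n-2m+2$ and $n_1=\dots=n_{m-1}=1$. Then $d_{L+1}+L=d$ and $\kappa_{L+1}\ge(m-1)n_0$. Let $\mathcal O_j$ be the set of $\nu$ for which, for some $K\ge j$, there are $l_1,\dots,l_{m-1}$ with $\|l_i\|\le K$ and $K^{-\kappa_i}<l_i\cdot\nu<2K^{-\kappa_i}$. This set is open.

It is also dense. Given a rational vector $\nu^0$, choose independent integer vectors $l_1,\dots,l_{m-1}$ orthogonal to it. The linear system $l_i\cdot\nu=\frac32K^{-\kappa_i}$ has solutions tending to $\nu^0$ as $K\to\infty$. Proposition \ref{cascade} applies to every $\nu$ in the residual set $\bigcap_j\mathcal O_j$.
\end{proof}

\section{Analytic part}\label{ana}

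\subsection{Normal form}

Consider the autonomous Hamiltonian $\tilde H=h_0(p)+\nu\cdot J+\e V(p,q,\phi)$, with $(J,\phi)\in\R^m\times\T^m$. We use P\"oschel's lemma in the following special case; see also \cite[Sect.~4]{BBGL}.

\begin{lemma}[Normal form lemma of \cite{Poe}]\label{nf}
There is $c_1>0$, depending only on $n,m,h_0,\sigma$, such that the following holds for $K$ large and $\e\le c_1r^2$. Let $D\subset\cU^\R_{\sigma/4}$, and let $\Lambda\subset\Z^{n+m}$ be a maximal lattice such that
\begin{equation}\label{nonres}
|\bk(\omega(p))|\ge2\Co Kr\qquad\forall\, p\in D,\quad\forall\,\bk\in\Z^{n+m}\setminus\Lambda,\ \|\bk\|\le K.
\end{equation}
Then there is a real-analytic symplectic change of coordinates $\Psi$, defined on $(D\times\R^m)_{r/2}\times\T^{n+m}_{\sigma/12}$, which moves the actions by at most $r/64$ and satisfies
\[
\tilde H\circ\Psi=h_0+\nu\cdot J+Z+V_* .
\]
Here all Fourier modes of $Z$ belong to $\Lambda$, and $|V_*|\lesssim\e e^{-K\sigma/12}$.
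\end{lemma}

The image of $\Psi$ contains all real points with actions in $D\times\R^m$. To see this, consider the real points whose actions are within $r/8$ of a given point of $D\times\R^m$. They form a connected set. By the bound on the displacement of the actions, the image of the real domain meets it in a nonempty, open and closed subset.

\begin{lemma}\label{plane}
Under the assumptions of Lemma \ref{nf}, let a solution of \eqref{ham} satisfy $p(t)\in D$ for $t\in[t',t'']$, where $t''-t'\le e^{K\sigma/12}$. Then $\dist(p(t'')-p(t'),\tilde\Lambda_\R)\le r$.
\end{lemma}

\begin{proof}
In the new coordinates $\partial_qZ\in\tilde\Lambda_\R$. So the component of $\dot p$ orthogonal to $\tilde\Lambda_\R$ comes from $V_*$ alone, and it is $O(\e e^{-K\sigma/12})$ by Cauchy's estimate. In the original coordinates the distance in question is therefore at most $r/32+O(\e)\le r$.
\end{proof}

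\subsection{The action near the separatrix}\label{separatrix}

For the examples we denote the angles by $(q,x)\in\T^d\times\T$, and write $\theta=(q,\phi)\in\T^{d+m}$. Let $Q=C_2K$, where the constant $C_2\ge1$ will be fixed in Sect.~\ref{dyn}. Define
\begin{equation}\label{example}
\begin{gathered}
f(\theta):=\sum_{\bk\in\Z^{d+m},\ \|\bk\|\le Q}(1-\cos\bk\cdot\theta),\qquad\mu:=e^{-(40+n+m)Q},\\
V:=-\tfrac14(1-\cos x)\big(1+\mu f(\theta)\big).
\end{gathered}
\end{equation}
On the complex strip of width $1$ we have $|1-\cos x|<3$ and, for $K$ large, $\mu|f|\le1/3$. So $V$ satisfies Hypothesis 2.

Assume that $\varrho:=\sqrt\e/2$ lies in $[r,2r]$, and put $\hat\nu=\nu/\varrho$. Take $\varrho t$ as the new time variable. The system with $h_0=\frac12\,p\cdot p$ then has the Lagrangian $\cL_0$, where for $c\in\R^d$
\[
\cL_c:=\tfrac12\|\dot q-c\|^2+\tfrac12\dot x^2+(1-\cos x)\big(1+\mu f(q,\hat\nu t)\big).
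\]
The original actions are $p=\varrho\,(\dot q,\dot x)$. We write $O^*(X)$ for a quantity bounded in modulus by $K^{O(1)}X$. Thus $\hat\nu$, $f$ and $\nabla f$ are $O^*(1)$ on the real domain.

Let $x_0(s)=4\arctan e^s$ be the separatrix of the pendulum. It satisfies $\dot x_0=2\sin(x_0/2)$ and $1-\cos x_0=2/\cosh^2s$. Set
\[
\cM_c^\pm(\theta):=\int_{\pm s>0}\frac{2f(\theta+s(c,\hat\nu))}{\cosh^2s}\,ds,\qquad\cM_c:=\cM_c^++\cM_c^- .
\]
The Fourier transform of $2/\cosh^2s$ is $g(y)=2\pi y/\sinh(\pi y/2)$. Therefore
\begin{equation}\label{melnikov}
\cM_c(\theta)-\cM_c(0)=\sum_{\|\bk\|\le Q}g(k\cdot c+l\cdot\hat\nu)\,(1-\cos\bk\cdot\theta),\qquad g(y)\ge e^{-2|y|}.
\end{equation}

Let $\cA_c(q,t;q',t')$ be the minimum of $\int_t^{t'}\cL_c$ over the curves in $\T^d\times\R$ going from $(q,\pi)$ to $(q',3\pi)$. By Tonelli's theory the minimum is achieved, minimizers are smooth solutions of the Euler--Lagrange equations of $\cL_0$, and $\cA_c$ is continuous.

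\begin{lemma}\label{action}
If $c=O^*(1)$ and $t'-t\ge\mu^{-2}$, then
\[
\cA_c(q,t;q',t')=8+\mu\cM_c^+(q,\hat\nu t)+\mu\cM^-_c(q',\hat\nu t')+O^*(\mu e^{-6Q}).
\]
Moreover, there is a minimizer with $0\le\dot x\lesssim1$ at both endpoints.
\end{lemma}

\begin{proof}
Since $\int_\pi^{3\pi}2|\sin(x/2)|\,dx=8$, the action of any competing curve equals
\begin{equation}\label{squares}
8+\frac12\int\|\dot q-c\|^2+\frac12\int\big(\dot x-2|\sin(x/2)|\big)^2+\mu\int(1-\cos x)f .
\end{equation}
For the upper bound, join $q$ to $q'$ with constant velocity $c+O(1/(t'-t))$, which is possible on the torus. Let $x(s)$ follow $x_0(s-t)$ for a time $\log(1/\mu)$, move linearly to $2\pi$ in unit time, and rest there. Let it leave $2\pi$ in the symmetric way, ending along $2\pi+x_0(s-t')$. For this curve \eqref{squares} equals the main term in the statement plus $O^*(\mu^2)$.

All terms of \eqref{squares} are nonnegative. Hence, along a minimizer, the first two integrals are $O^*(\mu)$. The function $2|\sin(x/2)|$ is $1$-Lipschitz. By the inequalities of Cauchy--Schwarz and Gronwall, for $t\le s\le t+3Q$,
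\[
\|q(s)-q-c(s-t)\|+|x(s)-x_0(s-t)|=O^*(e^{3Q}\sqrt\mu)=O^*(e^{-6Q}).
\]
The analogous estimate holds on $[t'-3Q,t']$. In the last integral of \eqref{squares} we keep only these two intervals, which is allowed because $f\ge0$. The range $|s|>3Q$ contributes $O^*(e^{-6Q})$ to $\cM_c^\pm$. The lower bound follows.

Finally, reflections of $x$ about $\pi$ and $3\pi$ preserve $\cL_c$. Folding a minimizer, we obtain one with $\pi\le x\le3\pi$, for which $\dot x\ge0$ at both ends. Its velocity $\dot x$ is bounded because $\ddot x$ and $\int\dot x^2$ are.
\end{proof}

\section{Dynamical argument}\label{dyn}

\subsection{Stability}

\begin{proof}[Proof of Theorem \ref{stab}]
Let $\kappa>N$, $K=\lfloor(c_1/\e)^{1/(2\kappa)}\rfloor$ and $r=K^{-\kappa}$, so that $\e\le c_1r^2$. Consider a solution with $p(0)\in\cU$. Let $0<t\le e^{K\sigma/12}$ be such that $p([0,t])\subset\cU^\R_{\sigma/4}$. Choose times $0=t_0<t_1<\dots<t_{j_*}=t$ such that $p$ stays within distance $r$ of $p_j:=p(t_j)$ on $[t_j,t_{j+1}]$.

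Given an interval $I$ of indices, let $D$ be the arc described by $p$ between the first and the last of the times $t_j$, $j\in I$. By the definition of $S(p_j)$, condition \eqref{nonres} holds with $\Lambda=\Lambda_I$. Lemma \ref{plane} then shows that $(p_j)$ is a chain. By Propositions \ref{diam} and \ref{radius},
\[
\|p(t)-p(0)\|\lesssim K^{-(\kappa-N)} .
\]
In particular, for small $\e$ the solution cannot leave $\cU^\R_{\sigma/4}$ before the time $e^{K\sigma/12}$. Negative times are treated in the same way. So \eqref{nek} holds for all $a<1/(2\kappa)$ and $b<(\kappa-N)/(2\kappa)$. Letting $\kappa$ decrease to $N$ gives $N_*\le N$.
\end{proof}

\subsection{Drift along resonant paths}

\begin{proposition}\label{shadow}
Assume that $\kappa$ is attained along $\cK$. There are $C,C_2$ such that, for all large $K\in\cK$ and $2K^{-\kappa}\le\sqrt\e\le4K^{-\kappa}$, the system with $h_0=\frac12\,p\cdot p$ and $V$ given by \eqref{example} has a solution satisfying \eqref{drift}.
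\end{proposition}

\begin{proof}
Take the polygonal line provided by Definition \ref{def.path}. Choose $C_2$ so that, in (P1), $\|\bk\|\le Q$ and $|\bk(\omega)|\le Qr$. We use the rescaled time of Sect.~\ref{separatrix}.

{\sc Step 1: the functional.} Dilate the line by $1/\varrho$. Subdivide it by points $c_0,\dots,c_{j_*}$, which include its vertices, so that
\[
\|c_j-c_{j-1}\|\le\mu^2,\qquad c_j=O^*(1),\qquad j_*=O^*(\mu^{-2}).
\]
Let $S_j$ be the set attached to the side containing $[c_{j-1},c_j]$. There are real numbers $\alpha_{j,\bk}=O^*(\mu^2)$ such that
\begin{equation}\label{coeff}
\sum_{\bk\in S_j}\alpha_{j,\bk}\,k=c_j-c_{j-1},\qquad\sum_{\bk\in S_j}\alpha_{j,\bk}\,l\cdot\hat\nu=-\tfrac12\big(\|c_j\|^2-\|c_{j-1}\|^2\big).
\end{equation}
Indeed, the first equation is solved by (P2) and Cramer's rule, since the $k$ are integer vectors of norm at most $Q$. The second is then arranged by adding a multiple of the combination in (P3), for which $\frac12\le l\cdot\hat\nu\le K$.

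Fix a smooth $2\pi$-periodic function $\chi$ with $\chi(y)=y$ for $|y|\le1$, and put
\[
\Phi_j(\theta):=\sum_{\bk\in S_j}\alpha_{j,\bk}\,\chi(\bk\cdot\theta)=O^*(\mu^2).
\]
By Dirichlet's theorem there is $T$ with $2\mu^{-2}\le T\le e^{O(K)}$ and $\dist(T\hat\nu,2\pi\Z^m)\le\mu/j_*$. Set $t_0=0$ and $t_{j_*+1}=(j_*+1)T$. We minimize the continuous function
\begin{equation}\label{functional}
\sum_{j=0}^{j_*}\cA_{c_j}(q_j,t_j;q_{j+1},t_{j+1})-\sum_{j=1}^{j_*}\Phi_j(\theta_j),\qquad\theta_j:=(q_j,\hat\nu t_j),
\end{equation}
over the compact set where $q_0,\dots,q_{j_*+1}\in\T^d$ and $|t_j-jT|\le1/K$ for $1\le j\le j_*$.

{\sc Step 2: the minimum is interior.} Take a minimum point and an index $1\le j\le j_*$. Compare it with the configuration in which $(q_j,t_j)$ is replaced by $(0,jT)$. The point $(0,jT\hat\nu)$ is within $\mu$ of $0\in\T^{d+m}$, and $\cM^-_{c_{j-1}}=\cM^-_{c_j}+O^*(\mu^2)$. So Lemma \ref{action} gives
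\[
\cM_{c_j}(\theta_j)-\cM_{c_j}(0)\le O^*(e^{-6Q}).
\]
All terms of the sum in \eqref{melnikov} are nonnegative, and those with $\bk\in S_j$ have coefficient at least $e^{-2Q}$. Hence
\begin{equation}\label{pinned}
\dist(\bk\cdot\theta_j,2\pi\Z)=O^*(e^{-2Q})\qquad\forall\,\bk\in S_j .
\end{equation}
For the vector $l$ of (P3), the same bound follows for $(l\cdot\hat\nu)t_j$, and then for $(l\cdot\hat\nu)(t_j-jT)$. The last number has modulus at most $1$, and $l\cdot\hat\nu\ge\frac12$. Thus $|t_j-jT|=O^*(e^{-2Q})<1/K$.

{\sc Step 3: the minimum is an orbit.} Concatenate the minimizing arcs given by Lemma \ref{action}, adding $2\pi j$ to $x$ on the $j$-th one, and lift $q$ to $\R^d$. By \eqref{pinned} and \eqref{coeff}, near the minimum point
\[
\Phi_j(\theta_j)=(c_j-c_{j-1})\cdot q(t_j)-\tfrac12\big(\|c_j\|^2-\|c_{j-1}\|^2\big)t_j+\text{const}.
\]
Since $\cL_c=\cL_0-c\cdot\dot q+\frac12\|c\|^2$, a summation by parts shows that our curve is a local minimizer of
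\[
\int_{t_0}^{t_{j_*+1}}\cL_0\,dt+c_0\cdot q(t_0)-c_{j_*}\cdot q(t_{j_*+1}).
\]
The competitors are the piecewise smooth curves with $x(t_j)=(2j+1)\pi$. All positions $q(t_j)$ are free, and by Step 2 so are the times $t_1,\dots,t_{j_*}$.

Varying $q(t_j)$ shows that $\dot q$ is continuous at $t_j$. Varying $t_j$ shows that the energy is continuous, hence so is $\dot x^2$. Both one-sided values of $\dot x$ are nonnegative, so $\dot x$ is continuous. The curve is therefore a solution. Varying the endpoints gives $\dot q(t_0)=c_0$ and $\dot q(t_{j_*+1})=c_{j_*}$.

In the original variables, the first $d$ actions go from one end of the polygonal line to the other. The last action is initially $O(\varrho)$. The time needed is $(j_*+1)T/\varrho\le e^{O(K)}$, and $K\simeq\e^{-1/(2\kappa)}$. This proves \eqref{drift}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{instab}]
Apply Proposition \ref{shadow} to the numbers $\kappa'$ of Proposition \ref{attained}. Estimate \eqref{drift} for $\kappa'$ implies the same estimate for any smaller positive $\kappa$. In case (i) the intervals $[2K^{-\kappa'},4K^{-\kappa'}]$ cover all small values of $\sqrt\e$. Finally, if $\cU$ contains the closed ball of radius $C$ about the origin, \eqref{drift} contradicts \eqref{nek} for every $a>1/(2\kappa)$ and $b>0$. So $N_*\ge\kappa$.
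\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
The upper bound in \eqref{order} is \eqref{dioph.bound} in the limit $\tau\to m-1$. For the lower bound we use Theorem \ref{instab}(i). If $n<20\sqrt m$, then $N_*\ge m\ge(m+n\sqrt m)/21$. If $n\ge20\sqrt m$, then
\[
\sqrt m+5+(6mn)^{1/3}\le\frac n2,\qquad\frac{m-1}{\sqrt{m-1}+4}\ge\frac{\sqrt m}{5\sqrt2}.
\]
Hence $N_*\ge n\sqrt m/15\ge(m+n\sqrt m)/21$.

In the rest of the proof the implied constants are absolute. Let $m\le n^2$, so that $m^{-1/2}\le\eta\le2$. Take $\bar v=\lceil\sqrt{m/\eta}\,\rceil\le m$ in Theorem \ref{stab}(iii). The ratios $\bar v/n$, $\bar v/m$ and $\sqrt m/\bar v$ are $O(\sqrt\eta)$, and $n+m=\eta\,n\sqrt m$. So $N_*\le n\sqrt m\,(1+O(\sqrt\eta))$. On the other hand, the second term in \eqref{kappa.low} is $n\sqrt m\,(1+O(\eta^{2/3}))$. This proves \eqref{asy1}.

Let $m\ge n^2$. Theorem \ref{stab}(ii), with $\bar v=\lceil(mn)^{1/3}\rceil$ and $\tau\to m-1$, gives $N_*\le m+O((mn)^{2/3})$. Together with $N_*\ge m$, this proves \eqref{asy2}.
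\end{proof}

\end{document}
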